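\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\End}{{\rm End}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\PSL}{{\rm PSL}}

\begin{document}

\title{Universality of the spaces of Galois covers of curves
with simple group and given numerical type}
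\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $2g'+d\geq 4$. We determine which finite \'etale coverings of the moduli space of curves of genus $g'$ with $d$ marked points are unions of irreducible components of a space of Galois covers. They are exactly those which are trivialized by a (non abelian) level structure. For $g'\leq 2$ this means all of them.

Each such covering, connected or not, occurs for a simple Galois group $\PSL_N(\bF_p)$, within a single numerical type and a single homology class.
\end{abstract}

KEY WORDS: Hurwitz spaces, mapping class groups, congruence subgroups, finite simple groups, middle convolution.

MATHEMATICS SUBJECT CLASSIFICATION: 14H10, 14H30, 57K20, 57M12.

\section*{Introduction}

A covering of an algebraic curve can be deformed by moving the curve and the branch points, and its monodromy is carried along. Clebsch and Hurwitz turned this remark into a method: irreducible families of coverings correspond to orbits of a mapping class group on a finite set. For simple coverings of the line they found a single orbit.

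Fix now a finite group $G$, the genus $g'$ of the base curve and the number $d$ of branch points. The Galois coverings with these data form a finite \'etale covering $\sH(G)$ of the moduli stack $\fM_{g',d}$ of curves with $d$ unordered marked points. The first invariant of a component of $\sH(G)$ is the numerical type, which records the conjugacy classes of the local monodromies.

Catanese, L\"onne and Perroni \cite{CLP1} proved that the numerical type determines the component when $G$ is dihedral and $g'=0$, and they posed the general problem of finding invariants which separate the components. They expected difficulties from solvable groups, while for simple groups they pointed to the stability theorem of Dunfield and Thurston.

There is a good answer when the base is large compared with the group. For $g'$ large in terms of $G$, unramified coverings are classified by a class in $H_2(G,\bZ)$ \cite{DT}, and a refinement of this class does the same in the ramified case \cite{CLP2}. The theorem of Conway and Parker is the analogue for many branch points \cite{FV}.

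If instead $(g',d)$ is fixed and the group varies, one should first ask what the components can look like. Diaz, Donagi and Harbater \cite{DDH} showed that every curve over $\overline\bQ$ is birational to a Hurwitz space of coverings of the line with four branch points. Ellenberg and McReynolds \cite{EM} proved that every finite index subgroup of $\Gamma(2)\subset\SL_2(\bZ)$ containing $-1$ is the stabilizer of a covering of the punctured torus. Both results concern one dimensional moduli spaces, and coverings which are built as towers. As for simple groups, Funar and Lochak \cite{FL} found components of degree one over $\fM_{g'}$, and Chen, Lubotzky and Tiep \cite{CLT} did the same for the punctured torus.

In this paper we answer the question for all $(g',d)$ with $2g'+d\geq4$. There is an evident necessary condition: $\sH(G)$ becomes trivial over a suitable level structure. Theorem \ref{main} says that {\em there is no other condition, even if $G$ is required to be simple and the numerical type and the homology class are required to be constant}. Any finite collection of coverings of $\fM_{g',d}$ satisfying the necessary condition appears among the components of one such space. In particular every finite \'etale covering of $\fM_{0,d}$ $(d\geq4)$ or of $\fM_2$ appears, and in higher genus every congruence subgroup of the mapping class group is exactly the stabilizer of a covering with simple group.

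The main tool is a transform which takes an irreducible local system $V$ with finite monodromy to a projective local system on the same curve. Its fibre at a point $y_0$ is the cohomology of $V\otimes W$, where $W$ is a Heisenberg local system ramified at $y_0$. We prove that the transform always has Zariski dense monodromy and that it determines $V$ (Theorem \ref{transform}). No relation between the genus and the rank of $V$ is needed.

For $g'=0$ the transform is a form of Katz's middle convolution \cite{Katz}, whose compatibility with braids was exploited in \cite{DR} and \cite{Voe}. Heisenberg coefficients were used to construct representations of mapping class groups in \cite{BPS}, \cite{DRM} and \cite{DM}. The idea of restricting a representation of a mapping class group to the point pushing subgroup, and reducing it modulo primes to obtain simple quotients, is taken from \cite{FL}; see also \cite{CLT}.

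Our hypothesis leaves out only one hyperbolic case with moduli, the once punctured torus. The groups obtained are very large, and we make no claim about the other components of their Hurwitz spaces. Whether the necessary condition is automatic also for $g'\geq3$ is the congruence subgroup problem \cite{Iv}, which we do not solve. By Theorem \ref{main} it is equivalent to the following question: is every connected finite \'etale covering of $\fM_{g',d}$ a component of $\sH(G)$ for a simple group $G$?

\section{Preliminaries}

We assume throughout that $2g'+d\geq4$, and we set $m:=2g'+d-1\geq 3$.

\paragraph{Spaces of Galois coverings.}
Let $Y$ be a compact Riemann surface of genus $g'$, let $\sB=\{y_1,\dots,y_d\}\subset Y$, and let $y_0\in Y^*:=Y\setminus\sB$. Choose a geometric basis of
$$\Pi:=\pi_1(Y^*,y_0)=\langle\,\alpha_j,\beta_j,\gamma_i\ |\ \textstyle\prod_{j=1}^{g'}[\alpha_j,\beta_j]\,\gamma_1\cdots\gamma_d=1\,\rangle .$$
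Let $\Map=\Map(g',d)$ be the group of orientation preserving mapping classes of $(Y,\sB)$. Let $\Map_*$ be the analogous group in which $y_0$ is also kept fixed. We have Birman's exact sequence
$$1\to\Pi\to\Map_*\to\Map\to1 ,$$
and conjugation gives the natural action of $\Map_*$ on $\Pi$. A simple loop in $\Pi$ equals $(T_cT_{c'}^{-1})^{\pm1}$, where $c,c'$ are its parallel copies on the two sides of $y_0$ and $T_c$ denotes the Dehn twist. In particular $\gamma_i=T_{c_i}^{\pm1}$, where $c_i$ bounds a disc containing $y_0$ and $y_i$. For these facts see \cite{FM}. An element $\varphi\in\Map_*$ acts on homomorphisms and representations of $\Pi$ by $\varphi\mu:=\mu\circ\varphi^{-1}$.

Let $\sE(G)$ be the set of epimorphisms $\mu\colon\Pi\to G$ with $\mu(\gamma_i)\neq1$ for all $i$, modulo $\Aut(G)$. It is a finite $\Map$-set. Finite $\Map$-sets correspond to finite \'etale coverings of the stack $\fM_{g',d}$, and $\sE(G)$ corresponds to $\sH(G)$. Thus the orbits in $\sE(G)$ are the irreducible components of $\sH(G)$.

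\paragraph{Numerical type and homology class.}
The {\em numerical type} of $\mu$ is the unordered list of the conjugacy classes of the $\mu(\gamma_i)$, up to $\Aut(G)$.

\begin{definition}
Let $G$ be perfect, with universal central extension $\hat G$. Two monodromies $\mu,\mu'$ are {\bf homologous} if their values on the geometric basis have lifts $A_j,B_j,C_i$ and $A'_j,B'_j,C'_i$ to $\hat G$ such that $C_i'$ is conjugate to $C_i$ for each $i$, and
$$\textstyle\prod_j[A_j,B_j]\,C_1\cdots C_d=\prod_j[A'_j,B'_j]\,C'_1\cdots C'_d .$$
\end{definition}

Homologous monodromies have the same numerical type, and the homological invariants of \cite{DT}, \cite{CLP2} and \cite{FV} take the same value on them.

\paragraph{Congruence sets.}

\begin{definition}
A finite $\Map$-set is a {\bf congruence set} if the kernel of $\Map\to\Out(\Pi/K)$ acts trivially on it, for some characteristic subgroup $K\subset \Pi$ of finite index. A subgroup containing such a kernel is a {\bf congruence subgroup}.
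\end{definition}

For $g'\leq2$ every finite $\Map$-set is a congruence set. See \cite{DDH} and \cite{As} for $g'\leq1$, and \cite{Bo} for $g'=2$, $d\geq1$; the case $g'=2$, $d=0$ follows from the latter by \cite{HM}. We use this only in Corollary \ref{low}.

\paragraph{Two results on linear groups.}
The proofs rely on the following theorems.
\begin{itemize}
\item[(D)] (Deligne \cite[4.2.6]{De}.) The monodromy representation on the cohomology of the fibres of a smooth projective family over a smooth connected complex variety is completely reducible.
\item[(W)] (Weisfeiler \cite{We}.) Let $L$ be a number field. A finitely generated Zariski dense subgroup of $\SL_N(L)$ reduces onto $\SL_N(\bF_p)$ modulo all but finitely many of the primes of $L$ whose residue field is a prime field $\bF_p$.
\end{itemize}

\paragraph{The Heisenberg local system.}
Fix an integer $k\geq1$ and a prime
$$\ell>\max(k,\ 2g'+d,\ 5),\qquad \zeta:=e^{2\pi i/\ell}.$$
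Let $S:=Y^*\setminus\{y_0\}$, so that $\chi(S)=-m$. The free group $F:=\pi_1(S)$ has generators $\alpha_j,\beta_j,\gamma_1,\dots,\gamma_d,\gamma_0$ with the relation $\prod[\alpha_j,\beta_j]\gamma_1\cdots\gamma_d\gamma_0=1$.

We define a representation $W$ of $F$ on $(\bC^\ell)^{\otimes g'}$. The elements $\alpha_j,\beta_j$ act on the $j$-th factor by a diagonal matrix of order $\ell$ and a cyclic shift, with commutator $\zeta$. The elements $\gamma_1,\dots,\gamma_d$ act by the scalar $\zeta$, and $\gamma_0$ acts by $\zeta^{-g'-d}$. Then $W$ is irreducible and its image has exponent $\ell$. Moreover $[W(u),W(v)]=\zeta^{u\cdot v}$, where $u\cdot v$ is the intersection number, normalized by $\alpha_j\cdot\beta_j=1$.

The isomorphism class of $W$ is invariant under $\Map_*$. Indeed, after composing with a mapping class, the $\gamma_i$ act by the same scalars, and the $\alpha_j,\beta_j$ act by matrices of order $\ell$ with the same commutators. These relations define a full matrix algebra, which has only one irreducible module.

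Let $c\subset S$ be a separating simple closed curve which is not null homotopic in $S$. Denote by $S_c$ its side away from $y_0$, and by $S'_c$ the other side. If $S_c$ has genus $h$ and $b$ punctures, the invariance just proved shows that
\begin{equation}\label{scalar}
W(c)=\zeta^{\pm(h+b)}\neq1 .
\end{equation}
We call $c$ {\em essential} if both sides have negative Euler characteristic. There are two essential curves for which the $S_c$ are disjoint and have $\chi(S_c)=-1$: take one holed tori, or discs containing two points of $\sB$.

\paragraph{The transform of a local system.}
Call a complex representation $V$ of $\Pi$ {\em admissible} if it is irreducible and its image is finite of exponent dividing $k$. We regard it as a local system on $Y^*$, restrict it to $S$, and set
$$U:=V\otimes W,\qquad n:=\dim U,\qquad H=H(V):=H^1(S,U).$$
The images of $V$ and $W$ have coprime orders. Hence $U$ is irreducible, and $V$ is recovered from $U$ by restriction to $\ker W$. By \eqref{scalar}, $U(c)$ has no eigenvalue $1$ for any $c$ as above, including the loops around the punctures. In particular $H^0(S,U)=0$ and
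$$N:=\dim H=mn .$$

An element $\varphi\in\Map_*$ carries $V\otimes W$ to a local system isomorphic to $\varphi V\otimes W$, and the isomorphism is unique up to a scalar. So it induces an isomorphism
\begin{equation}\label{nat}
H(V)\longrightarrow H(\varphi V),
\end{equation}
well defined up to a scalar and compatible with composition. Let $\Lambda_V\supset\Pi$ be the stabilizer in $\Map_*$ of the class of $V$; it has finite index. We obtain a homomorphism
$$\rho_V\colon\Lambda_V\longrightarrow\PGL(H),$$
and \eqref{nat} conjugates $\varphi(\rho_V|_\Pi)$ to $\rho_{\varphi V}|_\Pi$. All of this can be done over $\overline\bQ$.

\section{The case $2g'+d\geq4$}

We can now state our main result.

\begin{thm}\label{main}
For a non empty finite $\Map(g',d)$-set $X$ the following are equivalent:
\begin{description}
\item[i)] $X$ is a congruence set;
\item[ii)] $X$ embeds equivariantly in $\sE(G)$ for some finite group $G$;
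\item[iii)] there is an integer $N\geq3$ such that, for infinitely many primes $p$, $X$ embeds equivariantly in $\sE(\PSL_N(\bF_p))$, and its image is represented by pairwise homologous monodromies. In particular these all have the same numerical type.
\end{description}
\end{thm}

\begin{cor}\label{low}
If $g'\leq2$, every finite \'etale covering of $\fM_{g',d}$ is a union of irreducible components of the space of $G$-coverings of one numerical type, for infinitely many simple groups $G$.
\end{cor}

Taking for $X$ the disjoint union of $r$ copies of $\Map/\Gamma$ we get, in any genus:

\begin{cor}
Let $\Gamma\subset\Map(g',d)$ be a congruence subgroup and let $r\geq1$. For infinitely many simple groups $G$ there are $r$ homologous $G$-coverings, lying in $r$ different components of $\sH(G)$, each of which has stabilizer exactly $\Gamma$.
\end{cor}

Theorem \ref{main} will be deduced by applying the following result twice.

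\begin{thm}\label{transform}
Let $V,V'$ be admissible representations.
\begin{description}
\item[i)] The group $\rho_V(\Pi)$ is Zariski dense in $\PGL(H(V))$.
\item[ii)] If an isomorphism of algebraic groups $\PGL(H(V))\to\PGL(H(V'))$ carries $\rho_V|_\Pi$ to $\rho_{V'}|_\Pi$, then $V\cong V'$.
\end{description}
\end{thm}

The plan is as follows. Powers of separating Dehn twists act on $H$ with two eigenvalues. Their eigenspaces determine the subspaces of classes supported on certain arcs, and these subspaces determine $U$.

\subsection{Auxiliary results}

We compute $H$ by means of cocycles $z\colon F\to U$, satisfying $z(uv)=z(u)+uz(v)$.

\begin{lemma}[Reflections]\label{refl}
For an essential curve $c$, restriction gives
$$H=H^1(S_c,U)\oplus H^1(S'_c,U).$$
Let $P_c$ be the projection onto the first summand, which has dimension $-\chi(S_c)n$. Then $T_c^k\in\Lambda_V$, and $\rho_V(T_c^k)$ is represented by
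$$r_c:=1+(\zeta_c-1)P_c ,$$
where $\zeta_c$ is a primitive $\ell$-th root of unity independent of $V$.
\end{lemma}

\begin{proof}
Since $U(c)-1$ is invertible, $H^*(c,U)=0$, and the decomposition follows from the Mayer--Vietoris sequence. Put the base point on $c$. Then $T_c^k$ is conjugation by $c^{\pm k}$ on $\pi_1(S_c)$ and the identity on $\pi_1(S'_c)$. It preserves $V$ and $W$, because $V(c)^k=1$ and $W(c)$ is a scalar.

Each class contains a unique cocycle with $z(c)=0$. For this cocycle $z(c^kuc^{-k})=U(c)^kz(u)$, and $U(c)^k$ is the scalar $W(c)^k\neq1$.
\end{proof}

\begin{lemma}[Local monodromies and homology class]\label{lift}
The values of $\rho_V$ on the geometric basis of $\Pi$ have lifts $A_j,B_j,C_i\in\GL(H)$ such that
\begin{description}
\item[i)] $\prod_j[A_j,B_j]\,C_1\cdots C_d$ is a scalar independent of $V$;
\item[ii)] $C_i$ is conjugate to $1_{N-n}\oplus\bigl(\zeta^{1-g'-d}\,V(\gamma_i)\otimes 1_W\bigr)^{\pm1}$, with a sign independent of $V$.
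\end{description}
In particular $C_i$ has finite order and is not a scalar.
\end{lemma}

\begin{proof}
Let $\tilde\Pi$ be the group of pairs $(\varphi,J)$ of the following kind. The automorphism $\varphi$ of $F$ represents a mapping class in $\Pi$ and induces the identity on $\pi_1(Y^*)$. The matrix $J\in\GL(W)$ satisfies $W(\varphi u)=JW(u)J^{-1}$ for all $u$.

This group does not depend on $V$. It maps onto $\Pi$, since a mapping class in $\Pi$ induces an inner automorphism of $\pi_1(Y^*)$. It acts linearly on $H$ by $z\mapsto(1\otimes J)\circ z\circ\varphi^{-1}$, and this action lifts $\rho_V$.

Let $(\varphi,J)$ lie in the kernel of $\tilde\Pi\to\Pi$. Then $\varphi$ is conjugation by some $f\in F$. As $\pi_1(Y^*)$ has trivial centre, $f$ is in the normal closure of $\gamma_0$. So $V(f)=1$, while $W(f)$ and $J$ are scalars. The pair acts on $H$ by the scalar $JW(f)^{-1}$, which is independent of $V$. Therefore any fixed lifts of the geometric basis to $\tilde\Pi$ give i).

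We lift $T_{c_i}$ to $(\varphi,1)$, where $\varphi$ is the identity on $\pi_1(S_{c_i})$ and conjugation by $c_i^{\pm1}$ on $\pi_1(S'_{c_i})$. This pair is in $\tilde\Pi$, because $W(c_i)$ is a scalar and $\pi_1(S'_{c_i})$ has cyclic image in $\pi_1(Y^*)$. Normalize cocycles by $z(c_i)=0$. Then the pair acts trivially on $H^1(S_{c_i},U)$. The other summand is identified with $U$ by evaluation on the loop around $y_i$, and there the pair acts by $U(c_i)^{\mp1}$. This is ii).
\end{proof}

By an {\em arc} we mean the interior of a simple path or loop in $Y$ which meets $\sB\cup\{y_0\}$ exactly in its ends. Let $U_e$ be the space of flat sections of $U$ along an arc $e$. If $Z$ is a finite union of disjoint oriented arcs, we have the Gysin sequence
\begin{equation}\label{gysin}
H^0(S\setminus Z,U)\longrightarrow\bigoplus_{e\subset Z}U_e\xrightarrow{\ \sum i_e\ }H\longrightarrow H^1(S\setminus Z,U).
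\end{equation}
Thus $I_e:=i_e(U_e)$ consists of the classes which vanish on $S\setminus e$.

We fix a cell decomposition $\Theta$ of $Y$, distinguishing two cases.

\medskip
\noindent\underline{I. $d\geq2$.} Let $\Theta$ be a decomposition into triangles, with vertex set $\sB\cup\{y_0\}$, in which each triangle has three distinct vertices. For $d=2$ take the preimages of the upper and lower half planes in the curve $w^{2g'+1}=t(t-1)$. Each further vertex is added by subdividing a triangle into three.

\medskip
\noindent\underline{II. $d\leq1$, hence $g'\geq2$.} Let $\Theta$ be the $4g'$-gon with opposite sides identified. Its only vertex is $y_0$, and $y_1$, if present, is its centre. The rotation of the polygon by $\pi$ reverses every edge. So the two ends of each edge are opposite at $y_0$, and any two edges cross there.

\medskip
At each corner of a face of $\Theta$, two distinct edges $e,e'$ and a third arc $e''$ bound a triangle without punctures. In case I the arc $e''$ is the third side. In case II it is the diagonal cutting off the corner. Let $\sA$ be the set of all these arcs $e,e',e''$. In case I they have distinct ends, and in case II they are non separating loops at $y_0$.

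A regular neighbourhood of $\overline{e\cup e'}$ in $Y$ is a disc with three marked points in case I, and a one holed torus with one marked point in case II. Since $m\geq3$, its boundary is essential. As $S\setminus(e\cup e')$ is connected, we get $H^0(S\setminus(e\cup e'),U)=0$. Orient the three arcs as the boundary of the triangle. Then \eqref{gysin} gives
\begin{equation}\label{corner}
i_e+i_{e'}\colon U_e\oplus U_{e'}\to H\ \text{ is injective},\qquad i_e(u)+i_{e'}(u)+i_{e''}(u)=0
\end{equation}
for every flat section $u$ on the triangle. In particular $i_e,i_{e'},i_{e''}$ are injective, and any two of $I_e,I_{e'},I_{e''}$ intersect trivially.

\begin{lemma}[The arcs determine the local system]\label{arcs}
Let $V,V'$ be admissible, and use primes for the objects attached to $V'$. A linear map $\Phi\colon H\to H'$ with $\Phi(I_e)\subset I'_e$ for all $e\in\sA$ is induced by a morphism of local systems $U\to U'$.
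\end{lemma}

\begin{proof}
Define $\phi_e\colon U_e\to U'_e$ by $\Phi\circ i_e=i'_e\circ\phi_e$. At a corner, apply $\Phi$ to the relation in \eqref{corner}, and subtract the same relation for the section $\phi_{e''}u$ of $U'$. We find
$$i'_e(\phi_eu-\phi_{e''}u)+i'_{e'}(\phi_{e'}u-\phi_{e''}u)=0 .$$
Hence $\phi_e=\phi_{e'}$ on the flat sections over the triangle.

The $\phi_e$ therefore glue to a morphism $\phi\colon U\to U'$ on a regular neighbourhood of the $1$-skeleton of $\Theta$, with the vertices removed. The rest of $S$ consists of discs with at most one puncture. So the fundamental group of this neighbourhood maps onto $F$, and $\phi$ extends to $S$.

The map induced by $\phi$ agrees with $\Phi$ on $I_e$ for each edge $e$ of $\Theta$. These subspaces span $H$ by \eqref{gysin}, since $H^1(\,\cdot\,,U)$ vanishes on a disc and on a punctured disc.
\end{proof}

Given a tensor decomposition $H=H_1\otimes H_2$, we say that operators $u\otimes1$ and subspaces $I\otimes H_2$ have {\em type $1$}. Type $2$ is defined symmetrically.

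\begin{lemma}[The reflections determine the arcs]\label{cut}
Let $e\in\sA$.
\begin{description}
\item[i)] $I_e$ is an intersection of kernels or images of projections $P_c$, given by a formula independent of $V$.
\item[ii)] If $H=H_1\otimes H_2$ and every $P_c$ has type $1$ or $2$, then $I_e$ has type $1$ or $2$.
\end{description}
\end{lemma}

\begin{proof}
In case I, let $c$ be the boundary of a disc neighbourhood of $\bar e$. Then $I_e$ is the image or the kernel of $P_c$, and both claims follow.

In case II, the surface $S\setminus e$ has positive genus. Its fundamental group is a free factor of $F$ of rank $m$. Choose for it a basis $a,b,\delta_1,\dots,\delta_{m-2}$ of simple loops, meeting only in the base point, such that for each $\delta=\delta_j$ the ends occur in the cyclic order
$$a_{\rm out},\ b_{\rm out},\ a_{\rm in},\ b_{\rm in},\ \delta_{\rm out},\ \delta_{\rm in}.$$
Sliding an end of $a$ or of $b$ along $\delta$, we see that each of the pairs
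\begin{equation}\label{tori}
(a,b),\qquad(\delta a,b),\qquad(a,b\delta)
\end{equation}
is a basis of $\pi_1(S_c)$ for a one holed torus $S_c\subset S\setminus e$. We claim that $I_e$ is the intersection of the kernels of the corresponding $P_c$, for all $\delta=\delta_j$. It is clearly contained in this intersection.

Conversely, let $z$ be a cocycle which is a coboundary on each of these tori. We may assume $z(a)=z(b)=0$. The second and third pairs in \eqref{tori} then give vectors $v,v'\in U$ with
\begin{equation}\label{two}
bv=v,\quad z(\delta)=\delta av-v,\qquad\text{and}\qquad av'=v',\quad z(\delta)=\delta v'-b^{-1}v' .
\end{equation}
Set $a_W:=1\otimes W(a)$ and $b_W:=1\otimes W(b)$. These are powers of $U(a)$ and $U(b)$ respectively, since $k$ is prime to $\ell$. Every element of $F$ permutes the eigenspaces of $a_W$, and also those of $b_W$. Thus $z(\delta)$ lies in a sum of at most two eigenspaces of $b_W$, and in a sum of at most two eigenspaces of $a_W$.

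Since $a\cdot b=\pm1$, the space $U$ is, as a module for $a_W$ and $b_W$, a direct sum of copies of $\bC^\ell$. In each copy the two eigenbases are related by the Fourier transform. For a non zero function on $\bZ/\ell$, the sizes of its support and of the support of its Fourier transform have product at least $\ell>4$. Hence $z(\delta)=0$ for every $\delta=\delta_j$. This proves the claim and i).

For ii), let $P$ be the projection attached to $(a,b)$, and $P'$ the one attached to another pair in \eqref{tori}. It suffices to show that they have the same type. Both have rank $n=N/m$. If their types differ, $\ker P\cap\ker P'$ has dimension $N(1-1/m)^2$, that is, codimension $2n-n/m$.

On the other hand, $H$ maps onto $H^1(\langle a,b,\delta\rangle,U)$, which has dimension $2n$. By \eqref{two}, the classes in the latter space which vanish on both tori form a subspace of dimension at most $n/\ell$, the dimension of an eigenspace of $a_W$ or $b_W$. So the codimension is at least $2n-n/\ell$. This contradicts $\ell>m$.
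\end{proof}

\begin{lemma}[Irreducibility]\label{irr}
The projections $P_c$, for $c$ essential, have no common invariant subspace other than $0$ and $H$. There is no decomposition $H=H_1\otimes H_2$ with $\dim H_1,\dim H_2>1$ in which every $P_c$ has type $1$ or $2$.
\end{lemma}

\begin{proof}
Let $D\to Y$ be the compact Galois covering with group $Q:=U(F)$. The local monodromies of $U$ fix no non zero vector, so $H=(H^1(D,\bC)\otimes U)^Q$. The $Q$-curves of the topological type of $D$, endowed with a level structure, form a smooth projective family over a smooth variety. Its monodromy group acts on $H$, with image in $\PGL(H)$ commensurable with $\rho_V(\Lambda_V)$. By (D) this action is completely reducible.

In characteristic zero, complete reducibility is preserved by commensurability and by passage to normal subgroups. The group $R$ generated by the $r_c$ is normal in the preimage of $\rho_V(\Lambda_V)$ in $\GL(H)$, since $\varphi$ conjugates $r_c$ to $r_{\varphi(c)}$. Hence $R$ acts completely reducibly. An endomorphism commuting with $R$ preserves each $I_e$, by Lemma \ref{cut}. It is therefore a scalar, by Lemma \ref{arcs} and the irreducibility of $U$. This proves the first assertion.

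Suppose given a decomposition as in the second assertion. By Lemma \ref{cut} each $I_e$, $e\in\sA$, has type $1$ or $2$. Two non zero subspaces of different types meet non trivially. So by \eqref{corner} the three subspaces at a corner have the same type. Since $\Theta$ is connected, all the $I_e$ have the same type, say $1$. They are then preserved by $1\otimes\End(H_2)$, and Lemma \ref{arcs} gives $\dim H_2=1$.
\end{proof}

The last lemma is linear algebra, of a kind familiar from Lie algebras graded by the root system $A_2$.

\begin{lemma}[Three idempotents]\label{three}
Let $\fs\subset\mathfrak{sl}(H)$ be a simple Lie algebra acting irreducibly. Assume that $\fn:=\bC\oplus\fs$ contains non zero idempotents $P_1,P_2,P_3$ with sum $1$ and with $P_iP_j=0$ for $i\neq j$. Then $\fs=\mathfrak{sl}(H)$.
\end{lemma}

\begin{proof}
The weight decomposition for the ${\rm ad}\,P_i$ reads $\fn=\fn_0\oplus\bigoplus_{i\neq j}\fn_{ij}$, where $\fn_{ij}=P_i\fn P_j$ and $\fn_0$ is block diagonal. Let $\{h,i,j\}=\{1,2,3\}$, and let a product of subspaces denote the span of the products. Then
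$$\fn_{ij}\fn_{jh}=[\fn_{ij},\fn_{jh}]\subset\fn_{ih}.$$
We have $\fn_{ij}\neq0$. Otherwise $\fn_{ih}\fn_{hj}=0$ as well, and $P_jH\oplus\fn_{hj}H$ is a proper invariant subspace.

The operator ${\rm ad}\,P_i$ grades $\fs$ as $\fs_{-1}\oplus\fs_0\oplus\fs_1$, with $\fs_1=\fn_{ij}\oplus\fn_{ih}$. A highest weight vector in $\fs_1$ for the reductive algebra $\fs_0$ is also killed by $\fs_1$, so it is a highest root vector of $\fs$. Hence $\fs_1$ is an irreducible $\fs_0$-module. It contains the non zero submodule $\fn_{ij}\oplus\fn_{ij}\fn_{jh}$. Therefore, for every ordering of the indices,
$$\fn_{ij}\fn_{jh}=\fn_{ih},\qquad\text{and so}\qquad
\fn_{ij}\fn_{ji}\fn_{ij}=\fn_{ij}\fn_{ji}\fn_{ih}\fn_{hj}=\fn_{ij}.$$
By induction on the length, any product of off diagonal blocks which maps $P_jH$ to $P_iH$, with $i\neq j$, lies in $\fn_{ij}$.

The Lie algebra generated by the $\fn_{ij}$ is an ideal of $\fs$, hence equals $\fs$. By Burnside's theorem the associative algebra which they generate is $\End(H)$. Thus $\fn_{ij}=P_i\End(H)P_j$ for $i\neq j$, and these spaces generate $\mathfrak{sl}(H)$.
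\end{proof}

\subsection{Proof of Theorem \ref{transform}}

\noindent 1. Let $\fn$ be the Lie algebra generated by the identity and the $P_c$. By Lemma \ref{irr} it acts irreducibly, so $\fn=\bC\oplus\fs$ with $\fs$ semisimple.

If $\fs$ were not simple, we would have $H=H_1\otimes H_2$ with both factors of dimension greater than one, and $P_c=u_1\otimes1+1\otimes u_2$ with $u_1,u_2$ semisimple. Since $P_c$ has only two eigenvalues, one of $u_1,u_2$ would be a scalar. This is excluded by Lemma \ref{irr}, so $\fs$ is simple.

Take two essential curves for which the $S_c$ are disjoint and have Euler characteristic $-1$. Their projections $P_1,P_2$ have rank $n$, and $P_1P_2=P_2P_1=0$. The idempotent $P_3:=1-P_1-P_2$ has rank $(m-2)n>0$. By Lemma \ref{three}, $\fn=\mathfrak{gl}(H)$.

\medskip
\noindent 2. Let $\mathfrak g$ be the Lie algebra of the Zariski closure of the group $R$ generated by the $r_c$. The determinants of the $r_c$ are $\ell$-th roots of unity, so $\mathfrak g\subset\mathfrak{sl}(H)$. The eigenvalues $\zeta_c,1,\zeta_c^{-1}$ of ${\rm Ad}\,r_c$ are distinct, so ${\rm ad}\,P_c$ is a polynomial in ${\rm Ad}\,r_c$ and preserves $\mathfrak g$. By step 1, $\mathfrak g$ is $0$ or $\mathfrak{sl}(H)$.

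We exclude the first case by a classical argument of Blichfeldt. If $R$ is finite, the $P_c$ are orthogonal projections for an invariant Hermitian product. By irreducibility two of them do not commute. These two have a common invariant plane, on which they are non commuting projections of rank one. The corresponding $r_c$ then give two rotations of order $\ell\geq7$ with different axes in ${\rm PU}(2)={\rm SO}(3)$. No finite subgroup of ${\rm SO}(3)$ contains such a pair.

Hence $\rho_V(\Lambda_V)$ is Zariski dense in $\PGL(H)$.

\medskip
\noindent 3. The closure of $\rho_V(\Pi)$ is therefore a normal subgroup of $\PGL(H)$, and it remains to see that it is not trivial. For $d\geq1$ this follows from Lemma \ref{lift}. For $d=0$, the $k$-th power of the simple loop $[\alpha_1,\beta_1]$ acts as $(r_cr_{c'}^{-1})^{\pm1}$, where $S_c$ and $S_{c'}$ are disjoint, of genus $1$ and $g'-1$. This operator is $\zeta_c^{\pm1}$ on the image of $P_c$, and is the identity on the $n$-dimensional space $\ker P_c\cap\ker P_{c'}$. So it is not a scalar, and i) is proved.

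\medskip
\noindent 4. Let $\theta$ be an isomorphism as in ii). For $\varphi\in\Lambda_V\cap\Lambda_{V'}$, the elements $\theta\rho_V(\varphi)$ and $\rho_{V'}(\varphi)$ induce the same automorphism of the dense group $\rho_{V'}(\Pi)$, so they are equal. In particular $\theta$ maps the class of $r_c$ to the class of $r'_c$.

Now $\theta$ is induced by a linear isomorphism $\Phi$ from $H$, or from its dual, to $H'$. Consider the second case, and take $c$ with $\chi(S_c)=-1$. The contragredient of $r_c$ has eigenvalues $\zeta_c^{-1},1$ with multiplicities $n<N-n$. The operator $r'_c$ has eigenvalues $\zeta_c,1$ with the same multiplicities. So they are not conjugate up to a scalar, and this case cannot occur.

In the first case $\Phi r_c\Phi^{-1}=\lambda_cr'_c$ with $\lambda_c\{1,\zeta_c\}=\{1,\zeta_c\}$. This forces $\lambda_c=1$, because $\zeta_c^2\neq1$. Thus $\Phi P_c\Phi^{-1}=P'_c$ for all essential $c$. By Lemmas \ref{cut} and \ref{arcs}, $\Phi$ is induced by a non zero morphism $U\to U'$. Hence $U\cong U'$ and $V\cong V'$. \qed

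\subsection{Proof of Theorem \ref{main}}

Clearly iii) implies ii). To see that ii) implies i), take for $K$ the intersection of the kernels of all homomorphisms $\Pi\to G$. We prove that i) implies iii).

\medskip
\noindent 1. {\em Reduction modulo primes.} Let $X$ be a finite $\Map$-set. Let $(V_x)_{x\in X}$ be pairwise non isomorphic irreducible representations of $\Pi$, with finite image and of the same dimension, such that $\varphi V_x\cong V_{\varphi x}$.

We claim that there are an integer $N\geq3$ and a multiple $M$ of $N$ such that, for infinitely many primes $p\equiv1\pmod M$, there are monodromies $\mu_x\colon\Pi\to\PSL_N(\bF_p)$ with the following properties.
\begin{itemize}
\item[(a)] The $\mu_x$ define pairwise distinct elements of $\sE(\PSL_N(\bF_p))$.
\item[(b)] $\varphi\mu_x$ and $\mu_{\varphi x}$ are conjugate under $\PGL_N(\bF_p)$ for all $\varphi\in\Map_*$.
\item[(c)] Each $\mu_x(\gamma_i)$ has a lift to $\SL_N(\bF_p)$ of order dividing $M$.
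\item[(d)] If for each $i$ the conjugacy class of the matrix $V_x(\gamma_i)$ is independent of $x$, then the $\mu_x$ are pairwise homologous.
\end{itemize}

Choose $k$ and $\ell$ so that all the $V_x$ are admissible. Choosing bases over $\overline\bQ$, we get $\rho_x:=\rho_{V_x}|_\Pi\colon\Pi\to\PGL_N(\overline\bQ)$. Divide each matrix of Lemma \ref{lift} by an $N$-th root of its determinant, using the same root for equal determinants. The new matrices $A^x_j,B^x_j,C^x_i$ generate a Zariski dense subgroup of $\SL_N$, by Theorem \ref{transform} i). The $C_i^x$ still have finite order, and we let $M$ be a common multiple of these orders and of $N$.

Let $L$ be a number field containing the $M$-th roots of unity and the entries of all these matrices. Let it also contain the entries of the isomorphisms \eqref{nat}, for $x\in X$ and $\varphi$ in a finite generating set of $\Map_*$. Take a large prime $p$ which splits completely in $L$, and define $\mu_x$ by reduction modulo a prime above $p$. Then $\mu_x$ is onto by (W), $\mu_x(\gamma_i)\neq1$, and (b) and (c) hold.

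For $x\neq x'$, the pair $(\rho_x,\rho_{x'})$ has dense image in $\PGL_N\times\PGL_N$, by Theorem \ref{transform} and Goursat's lemma. So the function $\tau(A):={\rm tr}(A)\,{\rm tr}(A^{-1})$ takes different values on $\rho_x(u)$ and $\rho_{x'}(u)$, for some $u\in\Pi$. For large $p$ these values remain different after reduction. The automorphisms of $\PSL_N(\bF_p)$ are generated by conjugation in $\PGL_N(\bF_p)$ and by the inverse transpose, and they preserve $\tau$. This proves (a).

Under the hypothesis of (d), Lemma \ref{lift} shows that the reductions of $C_i^x$ and $C_i^{x'}$ have the same eigenvalues. They are diagonalizable over $\bF_p$, hence conjugate in $\SL_N(\bF_p)$. By the same lemma, and by our choice of the $N$-th roots, the product $\prod_j[A_j^x,B_j^x]\,C_1^x\cdots C_d^x$ is independent of $x$. Since $\SL_N(\bF_p)$ is the universal central extension of $\PSL_N(\bF_p)$ for $p\geq5$, we get (d).

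\medskip
\noindent 2. {\em A representation with small stabilizer.} From now on $X$ is a congruence set. Choose $K$ such that the kernel of $\Map\to\Out(Q)$ acts trivially on $X$, where $Q:=\Pi/K$. We construct an irreducible representation with finite image whose stabilizer lies in this kernel. As in \cite{EM}, we use several primes to mark several elements.

Choose distinct primes $q_h\equiv1\pmod{|Q|}$, one for each $h\in Q$. The cochain complex of the $Q$-covering of $Y^*$ consists of free modules, and $\chi(Y^*)<0$. So the semisimple $Q$-module ${\rm Hom}(K,\bF_{q_h})$ contains the regular module $\bF_{q_h}[Q]$. Let $\lambda_h\in\bF_{q_h}^*$ have the same order as $h$, and set
$$v_h:=\sum_{j=0}^{{\rm ord}(h)-1}\lambda_h^{-j}h^j\ \in\ \bF_{q_h}[Q]\subset{\rm Hom}(K,\bF_{q_h}).$$
Then $h$ is the only element of $Q$ which multiplies $v_h$ by $\lambda_h$. Consequently an automorphism of $\Pi$ fixing $v_h$ induces an automorphism of $Q$ fixing $h$.

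Consider the character $\eta:=\prod_h\exp(2\pi i\,v_h/q_h)$ of $K$. An automorphism of $\Pi$ fixing $\eta$ fixes every $v_h$, and so acts trivially on $Q$. The stabilizer of $\eta$ in $Q$ is trivial, as one sees from $v_1$. Thus $V_0:={\rm Ind}_K^\Pi\,\eta$ is irreducible, with finite image.

If $\varphi V_0\cong V_0$, then $\varphi\eta$ is a $Q$-conjugate of $\eta$, so $\varphi$ induces an inner automorphism of $Q$. Hence the stabilizer of $V_0$ acts trivially on $X$.

Let $O$ be the $\Map$-orbit of the class $o_0$ of $V_0$, which is finite. Applying step 1 to $O$ we get monodromies
$$\mu_o\colon\Pi\to G_0:=\PSL_{N_0}(\bF_{p_0}),\qquad o\in O,$$
satisfying (a), (b) and (c) with an integer $M_0$. We take $p_0$ so large that $(p_0-1)/M_0>|X|$. The $\mu_o$ have distinct kernels and $G_0$ is non abelian simple. So by Hall's lemma the product homomorphism $\Pi\to G_0^{\,O}$ is onto.

\medskip
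\noindent 3. {\em Representations of $G_0$.} Let $\Psi$ be the set of non trivial complex characters of $\bF_{p_0}^*$ which are trivial on the $M_0$-th roots of unity. Then $|\Psi|\geq|X|$. For $\psi\in\Psi$ let $R_\psi$ be the space of complex functions $f$ on $\bF_{p_0}^{N_0}\setminus\{0\}$ with $f(tw)=\psi(t)f(w)$. This is a representation of $\GL_{N_0}(\bF_{p_0})$. Since $N_0$ divides $M_0$, it gives a representation of $G_0$, whose class is invariant under conjugation by $\PGL_{N_0}(\bF_{p_0})$.

These representations of $G_0$ are irreducible and pairwise non isomorphic. Indeed, an intertwiner $R_\psi\to R_{\psi'}$ is given by an $\SL_{N_0}(\bF_{p_0})$-invariant kernel $\kappa$ with
$$\kappa(t'w',tw)=\psi'(t')\,\psi(t)^{-1}\kappa(w',w).$$
As $N_0\geq3$, the linearly independent pairs form a single orbit, and $\kappa$ vanishes on it because $\psi\neq1$. On the other pairs $\kappa$ is determined by the constant $\kappa(w,w)$, which is zero unless $\psi=\psi'$.

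Finally, suppose $C\in\SL_{N_0}(\bF_{p_0})$ satisfies $C^{M_0}=1$. Then $\psi$ is trivial on the eigenvalues of $C$, so the trace of $C$ on $R_\psi$ is the number of lines fixed by $C$. This number does not depend on $\psi$.

\medskip
\noindent 4. {\em Conclusion.} Choose an injection $\iota\colon X\to\Psi$. For $x\in X$ define $f_x\colon O\to\Psi$ by
$$f_x(\varphi o_0):=\iota(\varphi^{-1}x).$$
This is well defined by step 2. We have $f_{\varphi x}(\varphi o)=f_x(o)$, and the $f_x$ are distinct because $f_x(o_0)=\iota(x)$. Set
$$V_x:=\bigotimes_{o\in O}\ R_{f_x(o)}\circ\mu_o .$$

Since $\Pi\to G_0^{\,O}$ is onto, step 3 shows that the $V_x$ are irreducible and pairwise non isomorphic. They have finite image and the same dimension. By (b) and the $\PGL_{N_0}(\bF_{p_0})$-invariance of the $R_\psi$, we have $\varphi V_x\cong V_{\varphi x}$. By (c) and the end of step 3, the traces of all powers of $V_x(\gamma_i)$ are independent of $x$, and therefore so is its conjugacy class.

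We can now apply step 1 to the family $(V_x)_{x\in X}$. Properties (a), (b) and (d) give assertion iii). \qed

\end{document}
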